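\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\ch}{\operatorname{ch}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Descendents and the cohomology of the moduli spaces of stable pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that descendents generate the localized equivariant cohomology of the moduli spaces of stable pairs on toric 3-folds, both for the full torus and for the Calabi-Yau torus. The main step settles the nonsingularity conjectures of Pandharipande and Thomas for the 3-leg vertex: all the fixed schemes are unions of towers of $\PP^1$-bundles. Without localization, generation fails already for $\PP^3$.
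\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Descendents}
A stable pair on a nonsingular complex 3-fold $X$ consists of a pure 1-dimensional sheaf $F$ with proper support and a section which generates $F$ away from finitely many points. The pairs with $\chi(F)=n$ and $[F]=\beta$ form a fine moduli space $P_n(X,\beta)$, see \cite{pt}. The universal sheaf $\FF$ on $X\times P_n(X,\beta)$ defines the descendent classes
$$\tau_k(\gamma)=\pi_{P*}\big(\pi_X^*(\gamma)\cdot \ch_{2+k}(\FF)\big)\in H^*(P_n(X,\beta),\Q),\qquad \gamma\in H^*(X,\Q).$$

Much is known about the integrals of descendents against the virtual class. Their generating series were shown to be rational for toric $X$ by Pandharipande and Pixton \cite{pp}, and for superpositive curve classes by Anderson and Joyce \cite{aj}. We ask here how much of the moduli space the descendents see. For stable sheaves on $\PP^2$ or on a $K3$ surface, the corresponding classes generate the cohomology of the compact moduli spaces \cite{es,mar}. The proofs use the nonsingularity of the moduli spaces, which is not available for stable pairs.

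By a toric 3-fold we will mean a nonsingular quasi-projective toric 3-fold $X$ covered by the charts
$$U_v=\operatorname{Spec}\C[x_1,x_2,x_3]$$
centered at the fixed points $\mathsf{p}_v$ of the dense torus $\T$. We call $X$ Calabi-Yau if $x_1x_2x_3$ is the same character of $\T$ in every chart. The kernel of this character is the 2-dimensional Calabi-Yau torus $\T_0\subset\T$. The equivariant descendent $\tau_k(\mathsf{p}_v)$ is the restriction of $\ch_{2+k}(\FF)$ to $\mathsf{p}_v\times P_n(X,\beta)$.

\begin{Theorem}\label{gen}
Let $X$ be a toric 3-fold and $\G=\T$, or let $X$ be a toric Calabi-Yau 3-fold and $\G=\T_0$. Let $\sK$ be the fraction field of $H^*_\G(\bullet,\Q)$. The $\sK$-algebra
$$H^*_\G(P_n(X,\beta),\Q)\otimes_{H^*_\G(\bullet,\Q)}\sK$$
is generated by the descendents $\tau_k(\mathsf{p}_v)$.
\end{Theorem}

In particular, the equivariant descendent series of \cite{pp} determine the localized virtual classes themselves.

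\subsection{The vertex}\label{vert}
Let $A=\C[x_1,x_2,x_3]$ and $A_i=A[x_i^{-1}]$. Three partitions $\lambda,\mu,\nu$ define monomial ideals of finite colength in $\C[x_2,x_3]$, $\C[x_3,x_1]$, and $\C[x_1,x_2]$. Let $I_i\subset A_i$ be their extensions, and let
$$M=\bigoplus_{i=1}^3 A_i/I_i,\qquad O=A\cdot(1,1,1)\subset M.$$
All these modules are graded by the character lattice
$$\Lambda=\Z^3/\Z(1,1,1)$$
of $\T_0$. Let $\epsilon_i\in\Lambda$ be the weight of $x_i$. The weight spaces $M_w$ are finite dimensional.

For a finitely supported function $\delta:\Lambda\to\Z_{\geq0}$, let
$$\cQ(\delta\,|\,\lambda,\mu,\nu)\subset\prod_{w\in\Lambda}\operatorname{Gr}\big(\delta(w),M_w/O_w\big)$$
be the closed subscheme of collections $(N_w)$ satisfying $x_iN_w\subset N_{w+\epsilon_i}$. The $\T_0$-fixed schemes of the moduli spaces of stable pairs are assembled from the schemes $\cQ$, with one factor for each vertex.

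Pandharipande and Thomas \cite{pt2} showed that the components of the $\T$-fixed loci, with their reduced structures, are products of projective lines. They conjectured that the fixed schemes of $\T$ and of $\T_0$ are nonsingular, and evaluated the 3-leg vertex under that hypothesis. Theorem \ref{gen} will be deduced from the following result, which implies both conjectures.

\begin{Theorem}\label{tower}
For all $\lambda,\mu,\nu$, and $\delta$, the scheme $\cQ(\delta\,|\,\lambda,\mu,\nu)$ is either empty or an iterated $\PP^1$-bundle over a point.
\end{Theorem}

The proof rewrites a stable pair as a module of rank 2. The weight spaces of the module are lattices, so they define a map from the triangulated plane $\Lambda\otimes\mathbb{R}$ to the tree of $SL_2$ \cite{serre}. The map jumps along a system of disjoint curves, and each closed curve contributes a $\PP^1$.

The systems of curves are double-dimer configurations. Their relation to the box configurations of \cite{pt2} was discovered by Jenne, Webb, and Young \cite{jwy} in their proof of the combinatorial DT/PT correspondence. Varieties of maps from planar complexes to affine buildings were studied by Fontaine, Kamnitzer, and Kuperberg \cite{fkk}. The geometric DT/PT vertex correspondence was proven by Kuhn, Liu, and Thimm \cite{klt} via wall-crossing. We know of no earlier determination of the fixed schemes.

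For a toric Calabi-Yau 3-fold, Theorem \ref{tower} also computes the vanishing cycle cohomology. Let $P=P_n(X,\beta)$, and choose $\C^*\subset\T_0$ with the same fixed scheme as $\T_0$. For a component $Z\subset P^{\T_0}$ and a point $z\in Z$, let $\operatorname{ind}(Z)$ be the number of positive $\C^*$-weights of $T_zP$ minus the number of negative weights.

\begin{Corollary}\label{cy}
Let $X$ be a toric Calabi-Yau 3-fold.
\begin{enumerate}
\item[(i)] The localized $\T_0$-equivariant virtual class is
$$[P]^{vir}=\sum_Z(-1)^{\dim T_zP}\,2^{\dim Z}\,[z].$$
\item[(ii)] Suppose $P$ is projective. Let $\varphi$ be the sheaf of vanishing cycles \cite{bbdjs} associated to a $\T_0$-equivariant orientation. Then $H^*(P,\varphi)$ is pure, with Poincar\'e polynomial
$$\sum_Z y^{\operatorname{ind}(Z)}(y+y^{-1})^{\dim Z}.$$
\end{enumerate}
\end{Corollary}

Part (i) is the evaluation anticipated in \cite{pt2}. Part (ii) uses the localization theorem of Descombes \cite{des}.

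\subsection{Space curves}
The analogue of Theorem \ref{gen} in ordinary cohomology is false.

\begin{Theorem}\label{fail}
For all sufficiently large $d$ and all $n\geq -d^2/9$, the ring $H^*(P_n(\PP^3,d),\Q)$ is not generated by descendents. More precisely, there exist a nonsingular projective variety $Y$ of some dimension $m$, a morphism
$$f:Y\to P_n(\PP^3,d),$$
and a class $\alpha\in H^{2m-18}(P_n(\PP^3,d),\Q)$ for which $f^*\alpha$ has a nonzero component of Hodge type $(m-18,m)$.
\end{Theorem}

The class $\alpha$ is supported on pairs whose curves are nonsingular and lie on quartic $K3$ surfaces. It comes from a cusp form on a Noether-Lefschetz divisor. Components of the Hilbert scheme formed by such curves have been studied by Kleppe and Ottem \cite{ko}. The cusp form is constructed by the method of Kond\=o \cite{kondo} and of Gritsenko, Hulek, and Sankaran \cite{ghs}.

\subsection{Further directions}
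The results fall short of a theory for arbitrary 3-folds. Theorems \ref{gen} and \ref{tower} depend on the torus action, and they yield no new cases of the rationality conjecture for descendent series. Even for $\PP^3$, we do not know whether descendents generate the quotient of the cohomology by the kernel of the virtual intersection pairing.

\subsection{Plan of the paper}
Section \ref{fix} reduces the fixed schemes to the schemes $\cQ$. Theorem \ref{tower} is proven in Section \ref{three}. Theorem \ref{gen} and Corollary \ref{cy} follow in Section \ref{desc}. Section \ref{quart}, which can be read independently, contains the proof of Theorem \ref{fail}.

\section{Fixed schemes}\label{fix}

\subsection{Toric geometry}
Let $X$ and $\G$ be as in Theorem \ref{gen}. Any two coordinates of a chart $U_v$ have independent $\G$-weights. Hence, a closed $\G$-invariant subset of $U_v$ of dimension at most 1 lies on the axes, and an invariant finite set lies at the origin.

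Assign a partition to every compact $\T$-invariant curve of $X$, and the empty partition to every noncompact one. Each vertex $v$ receives three partitions $\lambda^v,\mu^v,\nu^v$. The schemes $\cQ(\delta^v\,|\,\lambda^v,\mu^v,\nu^v)$ are defined using the coordinates of $U_v$, whether or not $X$ is Calabi-Yau. They carry natural $\T$-actions.

\subsection{Vertex data}
The following description is due to \cite{pt2}. We give the argument in families since the scheme structure is the point at issue.

\begin{Proposition}\label{prod}
If $X$ is Calabi-Yau, the scheme $P_n(X,\beta)^{\T_0}$ is the disjoint union of the products
$$\prod_v\cQ(\delta^v\,|\,\lambda^v,\mu^v,\nu^v)$$
over the partitions and functions $\delta^v$ compatible with $n$ and $\beta$. For every toric $X$, the same holds for $P_n(X,\beta)^{\T}$ with each factor replaced by its $\T$-fixed scheme.
\end{Proposition}

\begin{proof}
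Let $B$ be a finitely generated $\C$-algebra with connected spectrum. Stable pairs have no automorphisms, so a $B$-point of $P_n(X,\beta)^\G$ is a $\G$-equivariant family of pairs with invariant section. The sheaf is supported on the compact invariant curves, and the section is surjective away from the points $\mathsf{p}_v$.

Over $U_v\cap\{x_1\neq0\}$, the family is induced from a flat family of finite subschemes of the slice $\{x_1=1\}=\C^2$. The stabilizer of the slice contains the antidiagonal torus of $\C^2$. The fixed points of this torus on $\operatorname{Hilb}(\C^2)$ are the monomial ideals, since each weight space of $\C[x_2,x_3]$ is free of rank 1 over $\C[x_2x_3]$. They are reduced because $\operatorname{Hilb}(\C^2)$ is nonsingular. The family is therefore constant away from the vertices and is given there by an assignment of partitions.

Let $F$ be the module of sections of the sheaf over $U_v\times\operatorname{Spec}B$. Inverting the three coordinates gives a $\Lambda$-graded map
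$$F\to M\otimes B$$
which takes the section to $(1,1,1)$. Each $F_w$ is flat over $B$. It is also finite over $B$, since $F$ is killed by a power of $x_1x_2x_3$ and each $A_w$ is free of rank 1 over $\C[x_1x_2x_3]$. By purity, the map is injective on every closed fiber. Hence, $F_w$ is a subbundle of $M_w\otimes B$ containing $O_w\otimes B$. The cokernel
$$N=F/(O\otimes B)$$
of the section has finite rank and defines a $B$-point of some $\cQ(\delta^v\,|\,\lambda^v,\mu^v,\nu^v)$.

Conversely, the preimage in $M\otimes B$ of such an $N$ is a finitely generated graded $A\otimes B$-module which is flat over $B$. Its fibers are submodules of $M$, so are pure. It agrees with $O\otimes B$ away from the origin. The modules at the various vertices therefore glue to an equivariant family of stable pairs. The two constructions are inverse to each other. The family is $\T$-equivariant exactly when each $N$ is $\T$-fixed.
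\end{proof}

\section{The 3-leg vertex}\label{three}

\subsection{Strategy}
Fix $\lambda,\mu,\nu$, and $\delta$. Write $\cQ=\cQ(\delta\,|\,\lambda,\mu,\nu)$, and assume $\cQ$ is not empty. We first express $M/O$ as a quotient $\cA/\cI$ of two modules of rank 2. A point of $\cQ$ becomes a module $L$ satisfying $\cI\subset L\subset\cA$. The main observation is that both inclusions hold automatically. The remaining conditions compare only neighboring weight spaces and can be solved.

Throughout the section, $B$ is a finitely generated $\C$-algebra.

\subsection{Lattices}\label{latt}
Let $R=\C[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]$ and $u=x_1x_2x_3$. Define
$$V=\frac{Re_1\oplus Re_2\oplus Re_3}{R(e_1+e_2+e_3)},\qquad
\cA=\sum_{i=1}^3A_ie_i\subset V,\qquad \cI=\sum_{i=1}^3I_ie_i\subset V,$$
with each $e_i$ of weight 0. Since $A_1\cap A_2\cap A_3=A$, the sequence
\begin{equation}\label{seq}
0\to A\to A_1\oplus A_2\oplus A_3\to\cA\to0
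\end{equation}
is exact. Hence, $\cA/\cI=M/O$.

\begin{Lemma}\label{auto}
Let $L\subset V\otimes B$ be a $\Lambda$-graded $A\otimes B$-submodule with $L_w=\cI_w\otimes B$ for all but finitely many $w$. Then
$$\cI\otimes B\subset L\subset\cA\otimes B.$$
\end{Lemma}

\begin{proof}
Let $g\in I_i$ be a monomial. The element $x_i^{-k}ge_i$ lies in $\cI$ for every $k$. For large $k$, its weight is not one of the finitely many exceptions, so it lies in $L$. Multiplying by $x_i^k$ gives $ge_i\in L$. The first inclusion follows.

Let $f\in L_w$. For large $k$ and every $i$, we have
$$x_i^kf\in\cI\otimes B\subset\cA\otimes B.$$
The image of $f$ in $(V/\cA)\otimes B$ is thus killed by a power of $\mathfrak{m}=(x_1,x_2,x_3)$. The local cohomology at $\mathfrak{m}$ of $V$ and of each $A_i$ vanishes, since some $x_i$ acts invertibly. By \eqref{seq},
$$H^0_{\mathfrak m}(V/\cA)=H^1_{\mathfrak m}(\cA)=H^2_{\mathfrak m}(A)=0.$$
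As $B$ is free over $\C$, we conclude $f\in\cA\otimes B$.
\end{proof}

Each $V_w$ is free of rank 2 over $\C[u^{\pm1}]$. Both $\cI_w$ and $\cA_w$ are finitely generated $\C[u]$-submodules which span $V_w$ after $u$ is inverted.

A {\em lattice of volume $a$} in $V_w\otimes B$ is a $B[u]$-submodule $L$ such that, for large $k$,
$$u^k\cI_w\otimes B\subset L\subset u^{-k}\cI_w\otimes B$$
and the image of $L$ in $(u^{-k}\cI_w/u^k\cI_w)\otimes B$ is a subbundle of rank $2k+a$. The following properties are immediate.
\begin{enumerate}
\item[$\bullet$] If $L\subset L'$ are lattices, then $L'/L$ is locally free over $B$. Its rank is the difference of the volumes.
\item[$\bullet$] Multiplication by a Laurent monomial takes lattices to lattices. The change in volume depends only on the monomial and on $w$.
\item[$\bullet$] Multiplication by $u$ lowers the volume by 2.
\end{enumerate}

By Lemma \ref{auto}, a $B$-point of $\cQ$ is the same as a collection of lattices $L_w\subset V_w\otimes B$ of volumes $\delta(w)$ for which
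\begin{enumerate}
\item[(a)] $x_iL_w\subset L_{w+\epsilon_i}$ for all $w$ and $i$,
\item[(b)] $L_w=\cI_w\otimes B$ for all but finitely many $w$.
\end{enumerate}
The Lemma then forces $L_w=\cI_w\otimes B$ whenever $\delta(w)=0$.

Two lattices are {\em equivalent} if one is a Laurent monomial times the other. The representatives in $V_w\otimes B$ of an equivalence class differ by powers of $u$. They are distinguished by their volumes, which run through a coset of $2\Z$.

Two classes are {\em adjacent} if they have representatives satisfying
$$uL'\subset L\subset L'$$
with $L'/L$ of rank 1. The relation is symmetric, and adjacent classes have opposite cosets of volumes in every weight. The classes adjacent to $[L']$ correspond bijectively to the line subbundles of the rank 2 bundle $L'/uL'$.

\subsection{Loops}
The edges $w\to w+\epsilon_i$ triangulate the plane $\Lambda\otimes\mathbb{R}$. The boundary of every triangle is an oriented cycle which uses each $\epsilon_i$ once. For a point of $\cQ$, define the {\em multiplicity} of the edge $w\to w'=w+\epsilon_i$ to be the rank of $L_{w'}/x_iL_w$. The multiplicities are determined by the volumes, so are the same for all points of $\cQ$.

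Going around a triangle multiplies by $u$. Hence, the three multiplicities sum to 2, and
$$uL_{w'}\subset x_iL_w\subset L_{w'}$$
for every edge. In multiplicity 0 or 2, one of the two inclusions is an equality. For lattices of volumes $\delta(w)$, condition (a) therefore implies:
\begin{enumerate}
\item[(a$'$)] the classes $[L_w]$ and $[L_{w'}]$ are equal along edges of even multiplicity and adjacent along edges of multiplicity 1.
\end{enumerate}
Conversely, (a$'$) implies (a), since a lattice is determined by its weight, class, and volume.

The multiplicities around a triangle are $(2,0,0)$ or $(1,1,0)$ in some order. In each triangle of the second kind, join the midpoints of the two edges of multiplicity 1. Every edge lies on two triangles, so the segments form a properly embedded 1-manifold
$$\Gamma\subset\Lambda\otimes\mathbb{R}$$
without boundary. The components of $\Gamma$ are {\em loops} and doubly infinite {\em arcs}. We call the components of the complement {\em regions}.

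The curve $\Gamma$ cuts each triangle into at most two pieces, and each piece contains a vertex. Two vertices of a piece are joined by an edge of even multiplicity, and pieces which meet along an edge have a vertex in common. Thus every region contains a vertex, and two vertices lie in the same region exactly when a path of edges of even multiplicity joins them. Condition (a$'$) now says that the class $[L_w]$ is constant on each region, and that the classes on the two sides of each component of $\Gamma$ are adjacent.

The regions on the two sides of an arc are unbounded. Each bounded region lies immediately inside a unique loop, its outer boundary.

\begin{Lemma}\label{finite}
There are only finitely many loops.
\end{Lemma}

\begin{proof}
Fix a closed point $L^0\in\cQ$ and a loop $\gamma$. Let $\rho$ and $\rho'$ be the regions immediately inside and outside $\gamma$. Replace the class of $\rho$ by a different class adjacent to that of $\rho'$. Then, moving inward, give each of the finitely many other regions enclosed by $\gamma$ any class adjacent to that of the region surrounding it.

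The cosets of volumes are unchanged, so the new classes have representatives $L_w$ of volumes $\delta(w)$. These satisfy (a$'$) and (b), and so define a point of $\cQ$. For a vertex $w\in\rho$, we have $L_w\neq L^0_w$, which is only possible if $\delta(w)>0$. Since $\delta$ has finite support and distinct loops have distinct inner regions, the Lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{tower}}\label{pf}
Every unbounded region contains a vertex with $\delta(w)=0$. Its class is therefore the constant class $[\cI_w\otimes B]$ for every $B$-point of $\cQ$. The adjacency conditions along the arcs involve only these constant classes, and they hold because $\cQ$ is not empty.

Order the loops $\gamma_1,\ldots,\gamma_\ell$ so that each loop precedes the loops which it encloses. Let $\rho_j$ and $\rho_j'$ be the regions immediately inside and outside $\gamma_j$. The region $\rho'_j$ is either unbounded or equal to $\rho_i$ for some $i<j$.

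A $B$-point of $\cQ$ gives, for $j=1,\ldots,\ell$ in turn, a class for $\rho_j$ adjacent to the class of $\rho'_j$. Conversely, any such sequence of choices has the correct cosets of volumes, as in the proof of Lemma \ref{finite}, and satisfies (a$'$). It satisfies (b) since only finitely many vertices lie in bounded regions. The bijection is natural in $B$. We obtain
$$\cQ=\cQ_\ell\to\cQ_{\ell-1}\to\cdots\to\cQ_0=\operatorname{Spec}\C,\qquad \cQ_j=\PP(E_j),$$
where $E_j$ is the rank 2 bundle $L_w/uL_w$ on $\cQ_{j-1}$ for a vertex $w\in\rho'_j$. \qed

\vspace{8pt}
For example, let $\lambda=\mu=\nu=(1)$, and let $\delta$ be 1 at $w=0$ and 0 elsewhere. The six edges at the origin have multiplicity 1, there is a single loop, and $\cQ=\PP(M_0/O_0)=\PP^1$.

\subsection{Line bundles}
For each loop $\gamma_j$, choose an edge $w\to w'=w+\epsilon_i$ which crosses it, and let
$$\cL_j=L_{w'}/x_iL_w.$$
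Up to a character of $\T$, the line bundle $\cL_j$ is the tautological quotient of $\PP(E_j)$ if $w'$ is outside $\gamma_j$, and the tautological subbundle if $w'$ is inside. Let $t_i$ be the $\T$-character of $x_i$. In terms of the universal bundles $N_w=L_w/\cI_w$, we have
\begin{equation}\label{kcl}
[\cL_j]=[N_{w'}]-t_i[N_w]+[\cI_{w'}/x_i\cI_w]
\end{equation}
in the $\T$-equivariant $K$-theory of $\cQ$. The last term is a constant representation.

\begin{Proposition}\label{comp}
Let $Z$ be either $\cQ$ or a connected component of $\cQ^\T$. Then $Z$ is an iterated $\PP^1$-bundle over a point, and $H^*(Z,\Q)$ is generated by the classes $c_1(N_w)$. Distinct components of $\cQ^\T$ have distinct $\T$-characters of $N=\bigoplus_wN_w$.
\end{Proposition}

\begin{proof}
The tower of Section \ref{pf} is $\T$-equivariant. Over a component of $\cQ_{j-1}^\T$, the bundle $E_j$ has one or two $\T$-weights. In the first case, the entire $\PP^1$-bundle is fixed. In the second, the fixed scheme consists of two sections, on which $\cL_j$ has different weights.

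By induction, each $Z$ is an iterated $\PP^1$-bundle with cohomology generated by the classes $c_1(\cL_j)$, and the weights of the $\cL_j$ distinguish the components of $\cQ^\T$. Now apply \eqref{kcl}.
\end{proof}

\section{Descendents}\label{desc}

\subsection{Restriction to the fixed locus}
Let $X$ and $\G$ be as in Theorem \ref{gen}, and let $P=P_n(X,\beta)$. By the localization theorem,
\begin{equation}\label{loc}
H^*_\G(P,\Q)\otimes_{H^*_\G(\bullet,\Q)}\sK=\prod_Z H^*(Z,\Q)\otimes\sK,
\end{equation}
where $Z$ runs over the components of $P^\G$. By Propositions \ref{prod} and \ref{comp}, each factor is a commutative local Artinian algebra with residue field $\sK$. The image of a class in the residue field will be called its {\em constant term} on $Z$.

Fix a component $Z$ and a vertex $v$. Let $N^v$ be the cokernel of the section at $v$, an equivariant vector bundle on $Z$. Let $\chi_1,\chi_2,\chi_3$ be the characters of the finite dimensional monomial quotients defined by $\lambda^v,\mu^v,\nu^v$. The inclusion
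$$O\to\bigoplus_{i=1}^3A/(I_i\cap A)$$
has a finite dimensional cokernel $C^v$, which depends only on the partitions. The Koszul resolution of the origin gives
\begin{equation}\label{kos}
[\FF]\big|_{\mathsf{p}_v\times Z}=\sum_{i=1}^3\chi_i\prod_{j\neq i}(1-t_j)+\big([N^v]-[C^v]\big)\prod_{j=1}^3(1-t_j).
\end{equation}
The Chern character of \eqref{kos} vanishes in degrees 0 and 1. Its other components are the descendents $\tau_k(\mathsf{p}_v)$.

Write $N^v=\bigoplus_\theta N^v_\theta\otimes\theta$ for the decomposition into $\G$-weights.

\begin{Lemma}\label{extract}
The constant terms of the classes $\tau_k(\mathsf{p}_v)$ on $Z$ determine the three partitions at $v$ and the ranks of the bundles $N^v_\theta$. Moreover, each $\ch_j(N^v_\theta)$ is a $\sK$-linear combination of $1$ and the classes $\tau_k(\mathsf{p}_v)|_Z$.
\end{Lemma}

\begin{proof}
The constant terms determine the virtual $\G$-representation obtained by restricting \eqref{kos} to a point of $Z$. On the subtorus
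$$t_1=1,\qquad t_2t_3=1$$
of $\G$, this representation is $\chi_1(1-t_2)(1-t_2^{-1})$. The restriction of $\chi_1$ records the lengths of the diagonals of $\lambda^v$, which determine $\lambda^v$. The other two partitions are found in the same way. Then \eqref{kos} determines the character of $N^v$.

Solving the Chern character of \eqref{kos} for $\ch^\G(N^v)$, we see each $\ch^\G_k(N^v)$ is a $\sK$-linear combination of 1 and the descendents. We have
$$\sum_{k\geq0}\ch_k^\G(N^v)\,z^k=\sum_\theta\sum_{j=0}^{\dim Z}\ch_j(N^v_\theta)\,z^je^{c_1(\theta)z}.$$
The elements $c_1(\theta)\in\sK$ are distinct, so the finitely many series $z^je^{c_1(\theta)z}$ are linearly independent over $\sK$. The equations can thus be solved for the classes $\ch_j(N^v_\theta)$.
\end{proof}

\subsection{Proof of Theorem \ref{gen}}
Let $\mathsf{D}$ be the subalgebra of \eqref{loc} generated by the descendents. A component $Z$ is determined by the partitions and the $\G$-characters of the bundles $N^v$. For $\G=\T_0$, these characters are the functions $\delta^v$, and the claim is the connectedness of $\cQ$. For $\G=\T$, the claim is part of Proposition \ref{comp}.

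By Lemma \ref{extract}, distinct components then define distinct homomorphisms $\mathsf{D}\to\sK$. Since $\mathsf{D}$ is Artinian, it contains the idempotent of every factor of \eqref{loc}. The projection of $\mathsf{D}$ to each factor is surjective by Lemma \ref{extract}, Proposition \ref{comp}, and the K\"unneth formula. Hence, $\mathsf{D}$ is the whole product. \qed

\subsection{Proof of Corollary \ref{cy}}
Each component $Z\subset P^{\T_0}$ is an iterated $\PP^1$-bundle. Let $\ell=\dim Z$. Since $\T_0$ preserves the Calabi-Yau form, Serre duality identifies the obstruction sheaf of $P$ equivariantly with $\Omega_P$. As $Z$ is nonsingular, its obstruction bundle is $\Omega_Z$, and
$$[Z]^{vir}=(-2)^\ell\,[z].$$
At $z$, the moving weights of the obstruction space are the negatives of the moving weights of $T_zP$. The virtual normal bundle therefore has Euler class $(-1)^{\dim T_zP-\ell}$ at $z$. Part (i) follows by virtual localization \cite{gp}.

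For part (ii), let $Z^+\subset P$ be the attracting set of $Z$ for $\C^*$. We use the main theorem of \cite{des}: for an oriented d-critical scheme with a $\C^*$-action preserving both structures, there is an isomorphism of monodromic mixed Hodge structures
$$H^*_c(Z^+,\varphi)\cong H^*_c(Z,\varphi_Z)\otimes\mathbb{L}^{\operatorname{ind}(Z)/2}.$$
Here $\varphi_Z$ is the sheaf of vanishing cycles of $Z$ for the induced orientation, and $\mathbb{L}^{1/2}$ has dimension, degree, and weight 1.

Our $Z$ is nonsingular, projective, and simply connected, so $\varphi_Z=\Q_Z\otimes\mathbb{L}^{-\ell/2}$. Hence, $H^i_c(Z^+,\varphi)$ is pure of weight $i$, and the Poincar\'e polynomial is
$$y^{\operatorname{ind}(Z)}(y+y^{-1})^\ell.$$
Since $P$ is projective, the sets $Z^+$ are the strata of a filtration by closed subsets. The connecting maps of the filtration vanish by comparison of weights. \qed

\section{Quartic surfaces}\label{quart}

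\subsection{A holomorphic form}
Let $p>3$ be a prime. Let $\mathsf{N}=\Z H\oplus\Z E$ be the lattice defined by
$$H^2=4,\qquad H\cdot E=p,\qquad E^2=0.$$
By \cite{nik}, $\mathsf{N}$ embeds primitively in the $K3$ lattice. The complement $\mathsf{N}^\perp$ has signature $(2,18)$. Let
$$\mathcal{M}=\widetilde{O}^+(\mathsf{N}^\perp)\backslash\mathcal{D}$$
be the 18-dimensional period space of $\mathsf{N}$-polarized $K3$ surfaces \cite{dol}. The group consists of the isometries which act trivially on the discriminant group and preserve the component $\mathcal{D}$ of the period domain.

We will use two results about modular forms for a lattice $\mathsf{L}$ of signature $(2,r)$ with $r\geq3$, see \cite{ghs,ghs2}.
\begin{enumerate}
\item[(i)] Suppose $\mathsf{L}$ is a primitive sublattice of the even unimodular lattice of signature $(2,26)$, and the complement has exactly $2k>0$ vectors of square $-2$. Then the quasi-pullback \cite{bkps} of the Borcherds form $\Phi_{12}$ is a nonzero cusp form for $\widetilde{O}^+(\mathsf{L})$ of weight $12+k$ and character $\det$.
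\item[(ii)] (Freitag's criterion) A nonzero cusp form of weight $r$ and character $\det$ defines a nonzero holomorphic $r$-form on every nonsingular projective model of the quotient.
\end{enumerate}

\begin{Proposition}\label{form}
For large $p$, every nonsingular projective model of $\mathcal{M}$ carries a nonzero holomorphic $18$-form.
\end{Proposition}

\begin{proof}
The discriminant group of $\mathsf{N}$ is cyclic of order $p^2$. The generator $H/p-4E/p^2$ has square $-4/p^2$.

Let $\mathsf{E}_8$ be negative definite, and let $\mathsf{A}_3\subset\mathsf{E}_8$ be spanned by a chain of three simple roots. The complement $\mathsf{A}_3^\perp$ has rank 5 and is nondegenerate modulo $p$. The 12 roots of $\mathsf{A}_3$ vanish on $\mathsf{A}_3^\perp$. For large $p$, every other root defines a nonzero linear form on $\mathsf{A}_3^\perp\otimes\FF_p$. The affine quadric
$$\{a^2=-4\}\subset\mathsf{A}_3^\perp\otimes\FF_p$$
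has $p^4+O(p^3)$ points, of which at most $2p^3$ lie on any given linear hyperplane. For large $p$, we can choose a point of the quadric on which none of the other roots vanishes. By Hensel's lemma, the point lifts to $a\in\mathsf{A}_3^\perp$ with $a^2\equiv-4$ modulo $p^2$, and hence modulo $2p^2$.

The sublattice
$$\mathsf{W}=\{\,x\in\mathsf{E}_8\ |\ x\cdot a\equiv0 \bmod p\,\}$$
has index $p$ and exactly 12 roots. Since $a\notin\mathsf{W}$, the element $a/p$ has order $p^2$ in the discriminant group of $\mathsf{W}$, so generates it. The square of $a/p$ is $-4/p^2$ modulo $2\Z$. Thus $\mathsf{W}$ and $\mathsf{N}$ have isomorphic discriminant forms, and $\mathsf{N}^\perp$ has the opposite form.

By \cite{nik}, $\mathsf{N}^\perp$ and $\mathsf{W}$ are primitive orthogonal complements in an even unimodular lattice of signature $(2,26)$. Now (i) yields a cusp form of weight 18, and (ii) applies.
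\end{proof}

\subsection{Curves}
Fix $p$ as in Proposition \ref{form}, and let $S$ be a $K3$ surface with Picard lattice $\mathsf{N}$. From
$$(aH+bE)^2=2a(2a+pb),$$
we see there are no classes of square $-2$, and every isotropic class has $H$-degree divisible by $p$. After changing the signs of both generators if necessary, $H$ is very ample and $E$ is base point free \cite{sd}. We view $S$ as a quartic in $\PP^3$.

Every large integer $d$ can be written as
$$d=4k+jp,\qquad k\geq5,\quad 1\leq j\leq4.$$
Let $C\in|kH+jE|$ be a nonsingular connected curve. It has degree $d$, and its genus satisfies
\begin{equation}\label{genus}
g-1=\frac{d^2-j^2p^2}{8}\geq\frac{d^2}{9}
\end{equation}
for large $d$. Since $C-4H$ is ample, Kodaira vanishing and the sequence
$$0\to\OO_{\PP^3}\to I_C(4)\to\OO_S(4H-C)\to0$$
give
\begin{equation}\label{coh}
h^0(I_C(4))=1,\qquad h^1(I_C(4))=0.
\end{equation}

Let $\mathcal{H}$ be the locus in the Hilbert scheme of nonsingular connected curves of degree $d$ and genus $g$ which satisfy \eqref{coh} and for which the unique quartic is nonsingular. By cohomology and base change, $\mathcal{H}$ is open, and the quartics form a smooth family over $\mathcal{H}$.

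\begin{Lemma}\label{dom}
For $n\geq1-g$, some irreducible component of $P_n(\PP^3,d)$ admits a dominant rational map to $\mathcal{M}$.
\end{Lemma}

\begin{proof}
Let $\mathcal{H}_0$ be the connected component of $\mathcal{H}_{red}$ containing $[C]$. The hyperplane class and the class of the curve are monodromy invariant Hodge classes on the quartics. The saturation of their span is $\mathsf{N}$. We obtain a period morphism
$$\mathcal{H}_0\to\mathcal{M}.$$
The line bundles $H$ and $kH+jE$ have no higher cohomology, so the embedding of $S$ and the curve $C$ extend to every small $\mathsf{N}$-polarized deformation of $S$. By the local Torelli theorem, the morphism is dominant.

The pairs for which all the fibers $F\otimes\C(x)$ have dimension at most 1 form an open set of $P_n(\PP^3,d)$. There, $\FF$ is a line bundle on its scheme theoretic support. The support is therefore flat and defines a morphism to the Hilbert scheme. The preimage of $\mathcal{H}_0$ is open in $P_n(\PP^3,d)$. It surjects onto $\mathcal{H}_0$, since any effective divisor of degree $n+g-1$ on a nonsingular curve of genus $g$ defines a stable pair of Euler characteristic $n$. One of its finitely many irreducible components dominates $\mathcal{M}$.
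\end{proof}

\subsection{Proof of Theorem \ref{fail}}
Let $P=P_n(\PP^3,d)$ with $d$ large and $n\geq-d^2/9$. By \eqref{genus}, Lemma \ref{dom} applies. Let $U$ be a nonsingular dense open set of the resulting reduced component which meets no other component. Then $U$ is open in $P_{red}$. Choose a projective resolution
$$f:Y\to\overline{U}\subset P$$
which is an isomorphism over $U$, and let $m=\dim Y$.

The form of Proposition \ref{form} pulls back to a nonzero holomorphic 18-form $\omega$ on $Y$. By Deligne's mixed Hodge theory, holomorphic forms on $Y$ inject into $H^*(U,\C)$. Poincar\'e duality on $U$ then provides a class $\alpha_0\in H_c^{2m-18}(U,\Q)$ which pairs nontrivially with $\omega$. Let $\alpha\in H^{2m-18}(P,\Q)$ be the extension of $\alpha_0$ by zero. We have
$$\int_Yf^*\alpha\cup\omega=\int_U\alpha_0\cup\omega\neq0,$$
so $f^*\alpha$ has a nonzero component of type $(m-18,m)$.

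The cohomology of $\PP^3$ is algebraic, so every polynomial in the descendents pulls back to an algebraic class on $Y$. Hence, $\alpha$ is not such a polynomial. \qed

\begin{thebibliography}{99}

\bibitem{aj} R. Anderson and D. Joyce, {\em The Pandharipande-Thomas rationality conjecture for superpositive curve classes on projective complex 3-manifolds}, arXiv:2604.05664.

\bibitem{bkps} R. Borcherds, L. Katzarkov, T. Pantev, and N. Shepherd-Barron, {\em Families of $K3$ surfaces}, J. Algebraic Geom. {\bf 7} (1998).

\bibitem{bbdjs} C. Brav, V. Bussi, D. Dupont, D. Joyce, and B. Szendr\H{o}i, {\em Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. {\bf 11} (2015).

\bibitem{des} P. Descombes, {\em Hyperbolic localization of the Donaldson-Thomas sheaf}, arXiv:2201.12215.

\bibitem{dol} I. Dolgachev, {\em Mirror symmetry for lattice polarized $K3$ surfaces}, J. Math. Sci. {\bf 81} (1996).

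\bibitem{es} G. Ellingsrud and S. A. Str{\o}mme, {\em Towards the Chow ring of the Hilbert scheme of $\PP^2$}, J. Reine Angew. Math. {\bf 441} (1993).

\bibitem{fkk} B. Fontaine, J. Kamnitzer, and G. Kuperberg, {\em Buildings, spiders, and geometric Satake}, Compos. Math. {\bf 149} (2013).

\bibitem{gp} T. Graber and R. Pandharipande, {\em Localization of virtual classes}, Invent. Math. {\bf 135} (1999).

\bibitem{ghs} V. Gritsenko, K. Hulek, and G. K. Sankaran, {\em The Kodaira dimension of the moduli of $K3$ surfaces}, Invent. Math. {\bf 169} (2007).

\bibitem{ghs2} V. Gritsenko, K. Hulek, and G. K. Sankaran, {\em Moduli of $K3$ surfaces and irreducible symplectic manifolds}, in Handbook of Moduli, Vol. I, International Press, 2013.

\bibitem{jwy} H. Jenne, G. Webb, and B. Young, {\em Double-dimer condensation and the PT-DT correspondence}, arXiv:2109.11773.

\bibitem{ko} J. O. Kleppe and J. C. Ottem, {\em Components of the Hilbert scheme of space curves on low-degree smooth surfaces}, Internat. J. Math. {\bf 26} (2015).

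\bibitem{kondo} S. Kond\=o, {\em On the Kodaira dimension of the moduli space of $K3$ surfaces II}, Compositio Math. {\bf 116} (1999).

\bibitem{klt} N. Kuhn, H. Liu, and F. Thimm, {\em The 3-fold $K$-theoretic DT/PT vertex correspondence holds}, arXiv:2311.15697.

\bibitem{mar} E. Markman, {\em Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. {\bf 544} (2002).

\bibitem{nik} V. Nikulin, {\em Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. {\bf 14} (1980).

\bibitem{pp} R. Pandharipande and A. Pixton, {\em Descendent theory for stable pairs on toric 3-folds}, arXiv:1011.4054.

\bibitem{pt} R. Pandharipande and R. P. Thomas, {\em Curve counting via stable pairs in the derived category}, Invent. Math. {\bf 178} (2009).

\bibitem{pt2} R. Pandharipande and R. P. Thomas, {\em The 3-fold vertex via stable pairs}, Geom. Topol. {\bf 13} (2009).

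\bibitem{sd} B. Saint-Donat, {\em Projective models of $K3$ surfaces}, Amer. J. Math. {\bf 96} (1974).

\bibitem{serre} J.-P. Serre, {\em Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
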